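\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmk}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hD}{\widehat{D}}
\newcommand{\nab}{\nabla}
\newcommand{\lap}{\Delta}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title{Sound Waves, Parametric Resonance and the Incompressible Limit for a Liquid with Free Surface Boundary}
\author{Claude}
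\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible limit of the Euler equations for a liquid with a free surface and no surface tension. The known results need the material derivative of the enthalpy to stay bounded as the Mach number $\eps$ tends to $0$, which means that the sound waves have amplitude $\delta=O(\eps)$. We prove uniform estimates for every small $\delta$, up to times of order $\eps\delta^{-1}|\log\eps|$. For $\delta=O(\eps|\log\eps|)$ this gives convergence on any interval where the incompressible flow is smooth and satisfies the Taylor sign condition. The time scale is sharp: beyond it, resonance between sound and short surface waves destroys every uniform bound for the geometry of the boundary. We prove this for all $\delta\gg\eps|\log\eps|$ in an external potential, and for $\delta\geq\eps^{\alpha}$, $\alpha<1/2$, without external force. In particular, uniform estimates are false for data that are well prepared in the usual sense. In the energy norm, on the other hand, we show that if the limiting pressure is positive then all solutions, even weak ones, converge as soon as their data do.
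\end{abstract}
\tableofcontents

\section{Introduction}
A perfect compressible liquid that fills a bounded region $\DD_t\subset\RR^n$, $n=2,3$, and is surrounded by vacuum obeys
\begin{equation}\label{E}
\rho D_tv=-\nab P-\rho\nab\Phi,\qquad D_t\rho+\rho\di v=0\qquad\text{in }\DD_t,
\end{equation}
where $D_t=\p_t+v\cdot\nab$. The boundary is carried by the flow, and $P=0$ on it. Here $\Phi(x)$ is a given smooth potential with bounded gradient. The case $\Phi=0$ is the problem of Lindblad and Luo \cite{LL}. We take the pressure law
\[
P=\eps^{-2}P_1(\rho),\qquad P_1\in C^\infty(0,\infty),\quad P_1'>0,\quad P_1(1)=0,\quad P_1'(1)=1,
\]
so that $\eps^{-2}$ is the parameter $\kappa$ of \cite{LL}, and we let $\eps\to0$.

\subsection{Enthalpy form and the size of the sound waves}
Let $h=\int_1^\rho P'(s)s^{-1}ds$ be the enthalpy. Then $e(h):=\log\rho(h)=f(\eps^2h)$ for a fixed smooth $f$ with $f(0)=0$ and $f'(0)=1$, and \eqref{E} reads
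\begin{equation}\label{EE}
D_tv=-\nab(h+\Phi),\quad e'(h)D_th+\di v=0\quad\text{in }\DD_t,\qquad h=0\quad\text{on }\p\DD_t.
\end{equation}
The Taylor coefficient is $a=-\nab_Nh$, where $N$ is the outer unit normal. The data $(v_0,h_0)$ are given on a fixed smooth domain $\Omega$ whose closure is diffeomorphic to a closed ball. We call them \emph{compatible} if $D_t^jh|_{t=0}$, computed from \eqref{EE}, vanishes on $\p\Omega$ for all $j\geq0$. We use the following theorem of Lindblad \cite{L}: if $\Phi=0$ and $\eps$ is fixed, smooth compatible data on such a domain with $a>0$ have a smooth solution for a short time.

Throughout, $(u,p)$ is a smooth solution on $[0,T]$ of the incompressible problem
\begin{equation}\label{IE}
(\p_t+u\cdot\nab)u=-\nab(p+\Phi),\quad\di u=0\quad\text{in }\Omega_t,\qquad p=0,\quad-\nab_Np>0\quad\text{on }\p\Omega_t,
\end{equation}
where $\Omega_t$ is carried by $u$ and $\Omega_0=\Omega$. Its initial values are $(u_0,p_0)$. Let $X(t,y)$ and $Y(t,y)$ be the flows of $v$ and $u$, starting from the identity. We write $\|\cdot\|_r$ for the norm of $H^r(\Omega)$. In these norms $(v,h)$ is composed with $X$, and $(u,p)$ with $Y$.

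We measure the sound waves in the data by a number $\delta=\delta(\eps)\geq\eps$ such that
\begin{equation}\label{delta}
\|\eps D_th\|_3+\|\eps^2D_t^2h\|_2\leq\delta\qquad\text{at }t=0.
\end{equation}
Roughly, the oscillating part of $h$ is $O(\delta)$ and $\di v=O(\eps\delta)$.

\subsection{History and background}
In a fixed domain, data with $\delta=O(1)$ are called well prepared, and their incompressible limit is classical \cite{Eb,Sc}. The first result with a free surface is that of Lindblad and Luo \cite{LL}, who extended the energies of Christodoulou and Lindblad \cite{CL}. It requires $D_t^jh=O(1)$ for $j\leq4$. They remark that energies built with $\eps D_t$ in place of $D_t$ are too weak to control the evolution of $a$. Gravity waves were treated in \cite{Lu}, surface tension in \cite{DL}, and an Eulerian proof was given in \cite{WZZ}.

The weakest preparation that we know of is due to J.~Zhang \cite{Z}. His energy contains $\|D_th\|_3+\|\eps D_t^2h\|_2$, so it corresponds to $\delta=O(\eps)$. A bound for $D_th$ is also assumed by Luo and Zhang \cite{LZ}, who describe it as optimal because it is used to propagate the sign of $a$, and its analogue is assumed by Gu and Wang \cite{GW}. Larger sound waves have been allowed in the presence of viscosity \cite{MRS}. For fixed sound speed, T.~Luo and R.~Zhang \cite{LuZ} recently proved Hadamard well-posedness at low regularity; their estimates also rest on a bound for $D_ta$.

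This leaves the question whether the result for fixed domains, $\delta=O(1)$, holds with a free surface, and if not, how large $\delta$ may be.

\subsection{Energy conservation and higher order energies}
Let $I(\rho)=\rho\int_1^\rho P(s)s^{-2}ds=\eps^{-2}I_1(\rho)$. Then $I$ is convex, $I'=h$ and $\rho I'-I=P$. We assume $|P_1|\leq C(1+I_1)$, as is true for the Tait laws $P_1=(\rho^\gamma-1)/\gamma$, $\gamma\geq1$. Classical solutions conserve
\begin{equation}\label{E0}
\int_{\DD_t}\Big(\tfrac12\rho|v|^2+I(\rho)+\rho\Phi\Big)dx.
\end{equation}
By a \emph{weak solution} we mean a bounded measurable set $\bigcup_t\{t\}\times\DD_t$, with functions $\rho>0$ and $v$ on it, such that for almost every $t$ the energy \eqref{E0} does not exceed its finite initial value, and
\begin{equation}\label{weak}
\begin{split}
\Big[\int_{\DD_t}\rho\phi\Big]_0^t&=\int_0^t\!\!\int_{\DD_{t'}}\rho(\p_t+v\cdot\nab)\phi,\\
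\Big[\int_{\DD_t}\rho v\cdot w\Big]_0^t&=\int_0^t\!\!\int_{\DD_{t'}}\Big(\rho v\cdot(\p_t+v\cdot\nab)w+P\di w-\rho\nab\Phi\cdot w\Big)
\end{split}
\end{equation}
for all smooth $\phi$ and $w$. Here $\DD_0$ may differ from $\Omega$. Classical solutions are weak solutions.

For a function $F$ write $F(\rho|\bar\rho)=F(\rho)-F(\bar\rho)-F'(\bar\rho)(\rho-\bar\rho)$. With $u$ and $p$ extended to $\RR^n$ as in Section \ref{sec:rel}, the energy distance to the incompressible flow is
\[
\dd(t)^2=\int_{\DD_t}\Big(\rho|v-u|^2+I\big(\rho|\rho(p)\big)\Big)dx+\int_{\DD_t\triangle\Omega_t}\min\big(1,\dist(x,\p\Omega_t)\big)dx.
\]
When $\rho$ is near $1$, the term $I(\rho|\rho(p))$ is comparable to $\eps^2|h-p|^2$. Our higher order norms are
\[
\NN_r=1+\|X\|_r+\|v\|_r+\|h\|_r+\|\eps D_th\|_{r-1}.
\]
They stay bounded for smooth data with $\delta=O(1)$.

\subsection{The main results}
The first theorem says that $D_ta$ is the only obstruction to a uniform bound for $\NN_r$, and that it enters with a coefficient independent of $r$.

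\begin{thm}\label{T1}
Let $(v,h)$ be a smooth solution of \eqref{EE} with $a>0$ and
\begin{equation}\label{K}
\|(X,v,h)\|_{C^2(\Omega)}+\|\eps D_th\|_{C^1(\Omega)}+\|(\p X/\p y)^{-1}\|_{L^\infty(\Omega)}\leq K.
\end{equation}
If $\eps\leq\eps_0(K)$, then for every $r\geq2$ there is $C=C(r,K)$, independent of $\eps$, such that
\[
\NN_r(t)\leq Ce^{Ct}\exp\Big(\frac12\int_0^t\sup_{\p\DD_{t'}}\Big(\frac{D_ta}{a}\Big)_+dt'\Big)\NN_r(0).
\]
\end{thm}

\begin{thm}\label{T2}
Fix $(u,p)$ and $M$. There is $\delta_0>0$ such that for all $A\geq1$, $s\geq6$ and $0<\sigma\leq1/2$ there is an integer $r$ with the following property. Consider a family of smooth data satisfying \eqref{delta} with $\eps\leq\delta\leq\delta_0$, and
\[
\NN_6(0)\leq M,\qquad\sup_\eps\NN_r(0)<\infty,\qquad\|v_0-u_0\|_0\leq\eps^{2\sigma}.
\]
Let
\[
T_\eps=\min\Big(T,\ A\,\frac{\eps|\log\eps|}{\delta}\Big).
\]
Then for small $\eps$, any smooth solution of \eqref{EE} with these data satisfies, for $t\leq T_\eps$,
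\begin{gather}
a\geq C^{-1},\qquad\NN_s\leq C,\qquad\|\eps D_th\|_3\leq C\delta,\qquad\|h-p\|_4\leq C(\delta+\eps^\sigma),\label{T2a}\\
\|X-Y\|_s+\|v-u\|_s\leq C\eps^{-\sigma}\big(\|v_0-u_0\|_0+\eps\delta\big),\label{T2b}
\end{gather}
with $C$ independent of $\eps$. If $\Phi=0$ and the data are compatible, a smooth solution exists on all of $[0,T_\eps]$.
\end{thm}

In particular the limit holds on the whole of $[0,T]$ when $\delta=O(\eps|\log\eps|)$, although $D_th$ may then be unbounded. So a uniform bound for $D_th$ is not necessary. Compatible data with any amplitude $\delta$ are constructed in Section \ref{sec:data}.

The next theorem shows that the order of $T_\eps$ cannot be increased, however smooth the data are. As in \cite{LL}, $\theta$ is the second fundamental form of $\p\DD_t$ and $l_0$ is the injectivity radius of its normal exponential map.

\begin{thm}\label{T3}
Let $n=3$, $e(h)=\eps^2h$, and let $\Omega$ be the unit ball. Let $\delta=\delta(\eps)\leq1$, and assume either
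\begin{itemize}
\item[(i)] $\Phi=0$, $u_0=(x_1,x_2,-2x_3)$, and $\delta\geq\eps^\alpha$ for some $\alpha<1/2$; or
\item[(ii)] $\Phi=|x|^2$ for $|x|\leq2$, $u_0=0$, and $\delta/(\eps|\log\eps|)\to\infty$.
\end{itemize}
In both cases $p_0=1-|x|^2$. For every $r$ there are a number $A$ and, for small $\eps$, smooth compatible data with $h_0>0$ in $\Omega$, $a|_{t=0}\geq1$ and
\begin{equation}\label{close}
\|h_0-p_0\|_r+\eps^{-1}\|v_0-u_0\|_r\leq\delta,
\end{equation}
that have the following property. For every $K$ and all $\eps\leq\eps_0(K)$, no smooth solution with these data satisfies
\begin{equation}\label{geom}
|\theta|+1/l_0\leq K
\end{equation}
throughout the interval $0\leq t\leq A\eps|\log\eps|/\delta$.
\end{thm}

For $r\geq4$, \eqref{close} implies \eqref{delta} with a constant multiple of $\delta$. Also, \eqref{T2b} implies \eqref{geom} for some $K$. So the two theorems concern the same data and the same time scale: for every $A$ some $r$ is enough, and no $r$ is enough for every $A$.

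Taking $\delta=\eps^{1/4}$ in (i) and letting $r$ and $K$ tend to infinity slowly with $1/\eps$, we get force-free compatible data with $a\geq1$ such that $h_0\to p_0$ and $\eps^{-1}(v_0-u_0)\to0$ in $C^\infty$, for which \eqref{geom} holds uniformly on no fixed time interval. Thus the theorem for well prepared data in a fixed domain is false with a free surface.

In the energy norm no preparation is needed beyond convergence of the data.

\begin{thm}\label{T4}
Suppose that $p>0$ in $\Omega_t$ for $t\in[0,T]$. For small $\eps$, every weak solution of \eqref{E} satisfies
\[
\dd(t)\leq C\big(\dd(0)+\eps^2\big)
\]
for almost every $t\leq T$ at which it is defined. The constant depends only on $(u,p)$, $\Phi$ and $P_1$.
\end{thm}

No sign condition, compatibility condition or derivative bound is imposed here on the compressible solution, and $h_0$ may be of any size $o(1/\eps)$. The hypothesis $p>0$ follows from the maximum principle if $\Phi=0$ and $\curl u=0$.

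\begin{rmk}
We list what is not proved. For $\Phi=0$ we do not know whether $T_\eps$ is sharp in the range $\eps|\log\eps|\ll\delta\leq\eps^{1/2-o(1)}$. Theorem \ref{T2} uses more derivatives than \cite{Z} needs when $\delta=O(\eps)$. For $\Phi\neq0$ it is stated as an a priori estimate, because \cite{L} has no force; the continuation argument works for any $\Phi$ for which short time existence holds. Theorem \ref{T4} does not assert that weak solutions exist.
\end{rmk}

\subsection{Outline of the proofs}
For Theorem \ref{T1} we apply only the derivatives $\eps D_t$ to the wave equation for $h$, and only tangential space derivatives to the Euler equations. In the second step we use the good unknowns of Alinhac \cite{Al}, as in \cite{Z}. The one singular term is a boundary integral containing $D_ta$. It is already present in the linearized energy; see \cite[Proposition 2.1]{LuZ}.

Theorem \ref{T4} is proved by the relative energy method \cite{Da}, which was applied to the low Mach number limit in fixed domains in \cite{FKM}. Related distances between flows in different domains appear in \cite{FH,IPTT,LuZ}.

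For Theorem \ref{T2} we show that $D_ta=O(\delta/\eps)$. Up to time $T_\eps$ the norm $\NN_r$ therefore grows at most by a power of $1/\eps$ that does not depend on $r$. Interpolation with the energy distance closes the estimates.

The mechanism of Theorem \ref{T3} is that of Faraday waves \cite{BU}, with the sound inside the liquid doing the shaking. Formally, a surface wave of wave number $\ell$ obeys $z''+a(t)\ell z=0$. Sound makes $a$ oscillate with amplitude $\delta$ and frequency $1/\eps$, so waves with $\ell\sim\eps^{-2}$ are in parametric resonance and grow like $e^{c\delta t/\eps}$. To prove this we derive an exact equation for one harmonic moment of the density and bound its error terms by the relative energy. We choose the sound so that $a$ is nearly a square wave. The resonant growth rate then nearly equals the upper bound for the growth of the relative energy, and the errors stay small.

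\section{Lagrangian coordinates and product estimates}\label{sec:lag}
In Sections \ref{sec:lag}--\ref{sec:euler} we assume \eqref{K}, and $\eps$ is so small that $\rho$ is near $1$. Constants depend on $K$ and on the number of derivatives, but not on $\eps$. We write $\p$ for derivatives in $y$. The operators $\nab=(\p X)^{-T}\p$, $\di$, $\curl$ and $\lap$ are the Eulerian ones, and $D_t$ commutes with $\p$. Put
\[
\hD=\eps D_t,\qquad q_j=\hD^jh,\qquad c=1/f'(\eps^2h).
\]
All $q_j$ vanish on $\p\Omega$, and $\di v=-\eps q_1/c$. The divergence of the momentum equation gives
\begin{equation}\label{wave}
q_2=c\lap h+R_0,\qquad R_0=c\big(\lap\Phi+\nab_iv^j\nab_jv^i-f''(\eps^2h)(\eps q_1)^2\big).
\end{equation}
In general we set $R_j=q_{j+2}-c\lap q_j$.

Let $U=(\p X,\p v,\p h,q_1)$. By \eqref{K}, $U$ is bounded in $C^1$. Let $\PP_k$ be the set of finite sums of terms
\[
g(\eps,y,X,v,h,U)\,\p^{\alpha_1}U\cdots\p^{\alpha_m}U,\qquad m\geq0,\quad|\alpha_i|\geq1,\quad\textstyle\sum|\alpha_i|\leq k,
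\]
where $g$ is smooth, up to $\eps=0$, on the set where $\p X$ is invertible.

\begin{lem}\label{alg}
(a) If $F\in\PP_k$, then $\|F\|_0\lesssim\NN_{k+1}$.

(b) If $F\in\PP_k$ and $F'\in\PP_l$ with $k,l\geq1$, then $\|FF'\|_0\lesssim\NN_{k+l}$.

(c) $R_0\in\PP_0$. For $j\geq1$, $q_j\in\PP_{j-1}$ and $R_j\in\eps\PP_j$.
\end{lem}
\begin{proof}
Part (a) is Moser's inequality $\|\p^{\alpha_1}U\cdots\p^{\alpha_m}U\|_0\lesssim\|U\|_{L^\infty}^{m-1}\|U\|_k$. In (b), a term of total order less than $k+l$ is covered by (a). A term of order $k+l$ has $m\geq2$. It is then a product of derivatives of $\p U$ of total order at most $k+l-2$, and we apply Moser's inequality to $\p U$.

For (c), we have $\hD X=\eps v$, $\hD v=-\eps\nab(h+\Phi)$, $\hD h=q_1$, and $q_2\in\PP_1$ by \eqref{wave}. Hence both $\p$ and $\hD$ map $\PP_k$ to $\PP_{k+1}$, and $q_j\in\PP_{j-1}$. Since $R_0$ is a function of $(X,\p X,\p v,\eps^2h,\eps q_1)$, we have $\hD R_0\in\eps\PP_1$. The commutator $[\hD,c\lap]$ has the form $\eps(\PP_0\p^2+\PP_1\p)$. The claim now follows by induction from $R_{j+1}=\hD R_j+[\hD,c\lap]q_j$.
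\end{proof}

We also use that, by interpolation, for $r\geq2$ and every $\eta>0$,
\begin{equation}\label{absorb}
\NN_{r-1}\leq\eta\NN_r+C_\eta.
\end{equation}

\section{Energy estimates for the wave equation}
For $r\geq2$ let
\[
W_r^2=\int_{\DD_t}\big(c^{-1}q_r^2+|\nab q_{r-1}|^2\big)dx.
\]
By Lemma \ref{alg}, $W_r\lesssim\NN_r$.

\begin{prop}
For $r\geq2$,
\begin{gather}
\Big|\frac{d}{dt}W_r^2\Big|\lesssim W_r^2+\eps^{-1}W_r\|R_{r-1}\|_0\lesssim\NN_r^2,\label{W1}\\
\sum_{j=0}^r\|q_j\|_{r-j}\lesssim W_r+\|X\|_r+\NN_{r-1},\label{W2}\\
\NN_r(t)\lesssim e^{Ct}\Big(\NN_r(0)+\sup_{[0,t]}\big(\|X\|_r+\|v\|_r\big)\Big).\label{W3}
\end{gather}
\end{prop}
\begin{proof}
The quantities $D_tc$ and $\nab v$ are bounded. So, up to $O(W_r^2)$, the derivative of $W_r^2$ is
\[
\frac2\eps\int_{\DD_t}\big(q_r\lap q_{r-1}+\nab q_r\cdot\nab q_{r-1}+c^{-1}q_rR_{r-1}\big)dx.
\]
The first two terms cancel, because $q_r=0$ on the boundary. Lemma \ref{alg} gives \eqref{W1}.

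In \eqref{W2} the terms $j=r-1,r$ are bounded by $W_r$, by Poincar\'e's inequality. Let $j\leq r-2$ and $m=r-j$. In the variables $y$, $\lap$ is uniformly elliptic, with Lipschitz leading coefficients and bounded first order coefficients. Apply the $H^2$ estimate for the Dirichlet problem to the tangential derivatives of $q_j$, and recover the normal derivatives from the equation. This gives
\[
\|q_j\|_m\lesssim\|\lap q_j\|_{m-2}+\|q_j\|_{m-1}+\sum_{i,l\geq1,\ i+l\leq m}\big\|\,|B_i|\,|\p^lq_j|\,\big\|_0,
\]
where $B_i\in\PP_i$ involves only derivatives of $\p X$. Since $\p^lq_j\in\PP_{l+j-1}$, Lemma \ref{alg}(b) bounds the terms with $l+j\geq2$ by $\NN_{r-1}$. The others have $j=0$, $l=1$, and are bounded by $1+\|X\|_r$. From $\lap q_j=c^{-1}(q_{j+2}-R_j)$, $\p c\in\PP_0$ and Lemma \ref{alg}(a) we get $\|\lap q_j\|_{m-2}\lesssim\|q_{j+2}\|_{m-2}+\NN_{r-1}$. Downward induction on $j$ proves \eqref{W2}.

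By \eqref{W2} and \eqref{absorb}, $\NN_r\lesssim1+W_r+\|X\|_r+\|v\|_r$. Then \eqref{W3} follows from \eqref{W1} and Gronwall's lemma.
\end{proof}

The next estimate says that small sound waves stay small.

\begin{prop}\label{amp}
Suppose that \eqref{delta} holds and that $\NN_6\leq M_1$ on $[0,t]$. Then
\[
\cA:=\sum_{j=1}^4\|q_j\|_{4-j}\leq Ce^{Ct}\delta,\qquad C=C(K,M_1).
\]
\end{prop}
\begin{proof}
Now $U$ is bounded in $H^5\subset C^3$, so the elements of $\PP_3$ are bounded pointwise. In particular $\|R_1\|_1+\|R_2\|_0\lesssim\eps$. By elliptic regularity for $c\lap q_j=q_{j+2}-R_j$, $j=1,2$, the three quantities
\[
\cA+\eps,\qquad W_4+\eps,\qquad\|q_1\|_3+\|q_2\|_2+\eps
\]
are comparable. In view of \eqref{W1} it is enough to prove that $\|R_3\|_0\lesssim\eps(\cA+\eps)$.

Write $c\lap=\sum_{1\leq|\alpha|\leq2}B_\alpha\p^\alpha$. The $B_\alpha$ and $R_0$ are smooth functions of $S=(X,\p X,\p^2X,\p v,\eps^2h,\eps q_1)$, and
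\[
R_3=\hD^3R_0+\sum_\alpha\big(\hD^3B_\alpha\,\p^\alpha h+3\hD^2B_\alpha\,\p^\alpha q_1+3\hD B_\alpha\,\p^\alpha q_2\big).
\]
We have $\hD^iS=O(\eps)$ pointwise for $i=1,2,3$. So the terms containing $q_1$ and $q_2$ are $O(\eps\cA)$ in $L^2$, and the others are $O(|\hD^3S|+\eps^2)$ by the chain rule. All components of $\hD^3S$ are $O(\eps^2)$, except for $\hD^3\p v=-\eps\p\nab q_2+O(\eps^2)$ and $\hD^3(\eps q_1)=\eps q_4$. These are $O(\eps\cA+\eps^2)$ in $L^2$.
\end{proof}

\section{Energy estimates for the Euler equations}\label{sec:euler}
In this section we prove Theorem \ref{T1}. Fix finitely many smooth vector fields $Z$ on $\overline\Omega$, independent of $t$ and tangent to $\p\Omega$, that span the tangent space of $\p\Omega$ at boundary points and $\RR^n$ at interior points. Let $Z^\alpha$ be a product of $r$ of them, and put
\[
\xi=Z^\alpha X,\qquad V=Z^\alpha v-\xi\cdot\nab v,\qquad H=Z^\alpha h-\xi\cdot\nab h.
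\]
The energy of order $r$ is
\begin{gather*}
E_r=1+\|X\|_r^2+\|\curl v\|_{r-1}^2+W_r^2+\sum_{|\alpha|=r}E_\alpha,\\
E_\alpha=\int_{\DD_t}\big(|V|^2+\eps^2c^{-1}H^2\big)dx+\int_{\p\DD_t}a\,(\xi\cdot N)^2dS.
\end{gather*}
Since $X(0,y)=y$, we have $E_r(0)\lesssim\NN_r(0)^2$.

\subsection{Bounds for $\NN_r$}
Any vector field $w$ satisfies $|\p w|\lesssim|\di w|+|\curl w|+\sum_Z|Zw|$ pointwise. We use this $r$ times to replace the derivatives in $\p^rv$ by fields $Z$. Apart from derivatives of $v$ of order less than $r$, the commutators have the form $B_i\p^lv$ with $i,l\geq1$, $i+l\leq r$, and $B_i$ as in the proof of \eqref{W2}. As there, they are bounded in $L^2$ by $\|X\|_r+\NN_{r-1}$. Also $\|\di v\|_{r-1}\lesssim\|q_1\|_{r-1}+\NN_{r-1}$. Hence
\[
\|v\|_r\lesssim\sum_\alpha\|V\|_0+\|\curl v\|_{r-1}+\|q_1\|_{r-1}+\|X\|_r+\NN_{r-1}.
\]
Together with \eqref{W2} and \eqref{absorb}, this gives $\NN_r^2\lesssim E_r$.

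\subsection{Computing $\frac{d}{dt}E_r$}
Below, $O(\NN_r)$ refers to the norm of $L^2(\Omega)$. If $g$ is $h$ or a component of $v$, then
\begin{equation}\label{good}
Z^\alpha\nab g=\nab(Z^\alpha g-\xi\cdot\nab g)+O(\NN_r).
\end{equation}
To see this, expand $Z^\alpha\big((\p X)^{-T}\p g\big)$. The terms in which the $r$ derivatives are shared between at least two factors are $O(\NN_r)$ by Lemma \ref{alg}(b). The commutators of $Z^\alpha$ with $\p$ give elements of $\PP_{r-1}$. What remains is $\nab Z^\alpha g-(\nab\xi^k)\nab_kg$. This proves \eqref{good}, since $\nab^2g$ is bounded.

We apply $Z^\alpha$ to \eqref{EE} and use \eqref{good}. The functions $D_t\nab v$ and $\hD\nab h$ are bounded by \eqref{K}, and $[Z^\alpha,c^{-1}]q_1\in\PP_{r-1}$. Therefore
\[
D_tV+\nab H=O(\NN_r),\qquad\eps^2c^{-1}D_tH+\di V=O(\NN_r).
\]
On the boundary we have $Z^\alpha h=0$, $\nab h=-aN$ and $D_tN_i=-N_k\nab_iv^k+(N\cdot\nab_Nv)N_i$. Thus
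\[
H=a\,\xi\cdot N,\qquad D_t(\xi\cdot N)=V\cdot N+(N\cdot\nab_Nv)\,\xi\cdot N.
\]
Since $\NN_r$ controls $\|h\|_r$ without a factor $\eps$, we have $\|V\|_0+\|H\|_0\lesssim\NN_r$. It follows that
\[
\frac{dE_\alpha}{dt}=-2\int_{\DD_t}\di(HV)\,dx+2\int_{\p\DD_t}H\,V\cdot N\,dS+\int_{\p\DD_t}D_ta\,(\xi\cdot N)^2dS+O(E_r).
\]
The first two integrals cancel. The other terms of $E_r$ have derivatives $O(\NN_r^2)$, by $D_tX=v$, $D_t\curl v\in\PP_0$ and \eqref{W1}. We conclude that
\[
\frac{dE_r}{dt}\leq\Big(\sup_{\p\DD_t}\Big(\frac{D_ta}{a}\Big)_++C\Big)E_r,
\]
and Theorem \ref{T1} follows.\qed

\section{Estimates for the relative energy}\label{sec:rel}
Let $w$ and $k$ be a smooth vector field and function on $[0,T]\times\RR^n$. Let $G_t$ be a smoothly moving bounded domain with $k=0$ on $\p G_t$. Put $D=\p_t+w\cdot\nab$, $\rho_k=\rho(k)$ and
\[
F_1=Dw+\nab(k+\Phi),\qquad F_2=Dk+\frac{\di w}{e'(k)}.
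\]
The energy of a weak solution relative to $(w,k)$ is
\[
\EE=\int_{\DD_t}\Big(\tfrac12\rho|v-w|^2+I(\rho|\rho_k)\Big)dx+\int(\one_{G_t}-\one_{\DD_t})P(\rho_k)\,dx.
\]

\begin{lem}\label{rel}
For almost every $t$ we have $\EE(t)\leq\EE(0)+\int_0^t(J_1+J_2)\,dt'$, where
\begin{align*}
J_1&=-\int_{\DD_t}\Big(\rho(v-w)^i(v-w)^j\nab_iw_j+\rho(v-w)\cdot F_1+P(\rho|\rho_k)\di w+(\rho-\rho_k)F_2\Big)dx,\\
J_2&=\int(\one_{G_t}-\one_{\DD_t})\big(P(\rho_k)\di w+\rho_kDk\big)dx.
\end{align*}
\end{lem}
\begin{proof}
Since $I(\rho|\rho_k)=I(\rho)-\rho k+P(\rho_k)$, the quantity $\EE$ equals the energy \eqref{E0} plus
\[
-\int_{\DD_t}\rho v\cdot w+\int_{\DD_t}\rho\big(\tfrac12|w|^2-k-\Phi\big)+\int_{G_t}P(\rho_k).
\]
We use \eqref{weak} for the first two integrals. The third has derivative $\int_{G_t}(P(\rho_k)\di w+\rho_kDk)$, because $P(\rho_k)=0$ on $\p G_t$. This gives the first two terms of $J_1$, the term $J_2$, and
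\[
-\int_{\DD_t}\Big(\big(P(\rho)-P(\rho_k)\big)\di w+(\rho-\rho_k)Dk\Big)dx.
\]
Finally we substitute $Dk=F_2-P'(\rho_k)\di w$.
\end{proof}

Where $k$ is bounded and $\eps$ is small, convexity and our assumption on $P_1$ give
\[
I(\rho|\rho_k)\gtrsim\eps^{-2}\min\big(|\rho-\rho_k|,|\rho-\rho_k|^2\big),\qquad|P(\rho|\rho_k)|\lesssim I(\rho|\rho_k),\qquad\rho\lesssim1+I(\rho|\rho_k).
\]
Let $d=\min(1,\dist(x,\p G_t))$. In our applications
\begin{equation}\label{sign}
(\one_{G_t}-\one_{\DD_t})P(\rho_k)\gtrsim d\qquad\text{on }\DD_t\triangle G_t.
\end{equation}
Then all terms of $\EE$ are nonnegative, and for any bounded function $g$ and fixed ball $B$,
\begin{equation}\label{use}
\begin{gathered}
\int_{\DD_t}|\rho-\rho_k||g|\lesssim\eps\EE^{1/2}\|g\|_{L^2(\DD_t)}+\eps^2\EE\|g\|_{L^\infty(\DD_t)},\\
\int_{\DD_t\setminus G_t}(1+\rho)d^2\lesssim\EE,\qquad|(\DD_t\triangle G_t)\cap B|\lesssim\EE^{1/2}.
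\end{gathered}
\end{equation}
For the last bound, split the set at $d=\EE^{1/2}$.

\begin{proof}[Proof of Theorem \ref{T4}]
By the Poincar\'e lemma, $u$ is the curl of a potential that is smooth in $(t,x)$. Extending the potential, we extend $u$ to a divergence free field with compact support. By the sign condition in \eqref{IE}, $p$ has a smooth extension that is negative outside $\overline{\Omega_t}$ and equals $-1$ for large $|x|$. Let $\chi$ be the Newtonian potential with $\lap\chi=-(\p_t+u\cdot\nab)p$. We apply Lemma \ref{rel} with
\[
G_t=\Omega_t,\qquad k=p,\qquad w=u+\eps^2\nab\chi.
\]
Since $p>0$ in $\Omega_t$, $|p|$ is comparable to $d$ and \eqref{sign} holds. The mass $\int\rho$ is $O(1+\EE)$ and also $O(1+\dd^2)$. So $\EE+\eps^4$ and $\dd^2+\eps^4$ are comparable.

By \eqref{IE}, $|F_1|\lesssim\eps^2+d\,\one_{\RR^n\setminus\Omega_t}$. By the choice of $\chi$, $F_2$ is $O(\eps^2)$ and has compact support. Hence $J_1\lesssim\EE+\eps^4$ by \eqref{use}. The function $(\p_t+u\cdot\nab)p$ vanishes on $\p\Omega_t$. So the integrand of $J_2$ is $O(d+\eps^2)$, with compact support, and $J_2\lesssim\EE+\eps^2\EE^{1/2}$. Gronwall's lemma gives $\EE(t)\lesssim\EE(0)+\eps^4$.
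\end{proof}

\begin{rmk}
The positivity of $p$ was used only on $\Omega_t\setminus\DD_t$. By \eqref{IE}, $p\gtrsim d$ in a collar of $\p\Omega_t$ of fixed width. So the theorem holds without the hypothesis $p>0$, as long as $\Omega_t\setminus\DD_t$ stays in that collar.
\end{rmk}

\section{Incompressible limit}
We now prove Theorem \ref{T2}. Suppose that on some interval $[0,t_1]\subset[0,T_\eps]$
\begin{equation}\label{boot}
\|X-Y\|_6+\|v-u\|_6+\|h-p\|_4+\|q_1\|_3\leq\eta.
\end{equation}
We fix $\eta$ small, depending only on $(u,p)$. Then \eqref{K} holds with a fixed $K$, $a$ is bounded below, $X(t,\cdot)$ is an embedding, and $\Omega_t\setminus\DD_t$ lies in the collar of the last remark. The constants $C_1,C_2,C_3$ below depend only on $(u,p)$ and $M$, and not on $r$.

\emph{The sound waves.} By \eqref{W3}, $\NN_6$ is bounded in terms of $M$ and $(u,p)$. Proposition \ref{amp} gives $\cA\leq C_1\delta$. On the boundary $a=|\nab h|$, so $D_ta=-\eps^{-1}\nab_Nq_1+O(1)$, and $|D_ta|/a\leq2C_2\delta/\eps$.

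\emph{The high norm.} Since $t_1\leq A\eps|\log\eps|/\delta$, Theorem \ref{T1} gives
\begin{equation}\label{high}
\NN_r\leq C\eps^{-C_2A}.
\end{equation}

\emph{The low norm.} Subtract from \eqref{wave} the equation $\lap p+\lap\Phi+\nab_iu^j\nab_ju^i=0$, each written in its own Lagrangian coordinates. Elliptic regularity gives
\begin{equation}\label{hp}
\|h-p\|_4\lesssim\|q_2\|_2+\|X-Y\|_4+\|v-u\|_3+\eps^2.
\end{equation}
At $t=0$ we have $X=Y$, and estimating the same difference in $H^{-1}$ gives $\|h_0-p_0\|_1\lesssim\delta+\|v_0-u_0\|_0$. Put $\Lambda=\|v_0-u_0\|_0+\eps\delta\geq\eps^2$. Then $\dd(0)\lesssim\Lambda$, so $\dd(t)\lesssim\Lambda$ by Section \ref{sec:rel}. The extension of $u$ is Lipschitz, and therefore $\|D_t(X-Y)\|_0\lesssim\dd(t)+\|X-Y\|_0$. Hence
\begin{equation}\label{low}
\|X-Y\|_0+\|v-u\|_0\lesssim\Lambda.
\end{equation}

\emph{Interpolation.} Take $r\geq(2+C_2A)s/\sigma$. By \eqref{high} and \eqref{low},
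\[
\|X-Y\|_s+\|v-u\|_s\leq C\Lambda^{1-s/r}\eps^{-C_2As/r}\leq C\eps^{-\sigma}\Lambda\leq C\eps^\sigma.
\]
This is \eqref{T2b}, and \eqref{T2a} follows from \eqref{W3} and \eqref{hp}. The left side of \eqref{boot} is now at most $C_3\delta+C\eps^\sigma$. It is less than $\eta/2$ if $\delta_0\leq\eta/(4C_3)$ and $\eps$ is small. At $t=0$ the same bound follows directly from the hypotheses, by interpolation and \eqref{hp}. By continuity, \eqref{boot} and its consequences hold for all $t\leq T_\eps$ at which the solution exists.

\emph{Existence.} Let $\Phi=0$ and let the data be compatible. By \cite{L} there is a smooth solution on a maximal interval $[0,t^*)$. Suppose that $t^*\leq T_\eps$. For fixed $\eps$, the bounds above and Theorem \ref{T1} control all Sobolev norms on $[0,t^*)$. So the solution extends smoothly to $t^*$. At that time it defines compatible data with $a>0$ on an embedded ball, and \cite{L} continues it further. This contradiction completes the proof.\qed

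\section{Existence of initial data satisfying the compatibility conditions}\label{sec:data}
The data in \cite[Section 7]{LL} contain no sound waves to leading order. The following construction allows us to prescribe them.

\begin{lem}\label{data}
Let $\psi_0\in C^\infty(\overline\Omega)$ satisfy $\lap^j\psi_0=0$ on $\p\Omega$ for all $j\geq0$. For $0\leq\beta\leq1$ and small $\eps$ there are compatible data
\[
h_0=p_0+\beta\psi_0+\tilde h,\qquad v_0=u_0+\eps\tilde v,
\]
with $\|(\tilde h,\tilde v)\|_{C^m}\leq C_m\eps$ for all $m$. If $u_0=0$, the bound is $C_m\eps^2$. The data are invariant under every orthogonal map that preserves $\Omega$, $u_0$, $\psi_0$ and $\Phi|_\Omega$.
\end{lem}
\begin{proof}
At $t=0$ we have $q_1=-c\di\tilde v$. By Lemma \ref{alg}(c), $q_j|_{t=0}$ is a differential expression of order $j$ in $(h_0,\tilde v)$ that is smooth in $\eps$. Up to terms of lower order,
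\[
q_{2m}=c^m\lap^mh_0,\qquad q_{2m+1}=-c^{m+1}\lap^m\di\tilde v.
\]
For $\eps=0$ we have exactly $q_2=\lap(h_0-p_0)$, and $q_{j+2}=\lap q_j$ for $j\geq1$.

Let $d$ be the distance to $\p\Omega$. We look for Taylor series
\[
\tilde h\sim\sum_{j=2,4,\dots}\gamma_j\frac{d^j}{j!},\qquad\tilde v\sim\sum_{j=3,5,\dots}\gamma_j\frac{d^j}{j!}\nab d,
\]
with functions $\gamma_j$ on $\p\Omega$. Then $q_0=q_1=0$ and $c=1$ on $\p\Omega$. For $j\geq2$, the condition $q_j|_{\p\Omega}=0$ expresses $\gamma_j$ as a smooth function of $\eps$, $\beta$, $y$ and the derivatives of $\gamma_2,\dots,\gamma_{j-1}$. By the hypothesis on $\psi_0$, this function vanishes when $\eps$ and the earlier $\gamma_i$ do. By induction, $\gamma_j=O(\eps)$ in every $C^m$. If $u_0=0$, the equations for $\tilde v=v/\eps$ are
\[
\hD X=\eps^2\tilde v,\qquad\hD\tilde v=-\nab(h+\Phi),\qquad\hD h=-c\di\tilde v.
\]
They contain only $\eps^2$, so then $\gamma_j=O(\eps^2)$.

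We sum the series as in Borel's lemma. Multiply the $j$-th term by a cutoff function of $d/d_j$ that equals $1$ near $0$. Choose $d_j$, independent of $\eps$ and $\beta$, so that this term has $C^{j-1}$ norm at most $2^{-j}\eps$, or $2^{-j}\eps^2$ if $u_0=0$. Every step preserves the symmetries.
\end{proof}

\section{Failure of the uniform estimates}
In this section we prove Theorem \ref{T3}. Let $\lambda=1$ in case (i) and $\lambda=0$ in case (ii). In case (ii) the incompressible solution is at rest. In case (i) it is one of the classical affine flows,
\[
Y=(\zeta y_1,\zeta y_2,\zeta^{-2}y_3),\qquad p=\tfrac12\zeta\zeta''(1-|y|^2),\qquad\zeta(\zeta^6+2)\zeta''=6\zeta'^2,
\]
with $\zeta(0)=\zeta'(0)=1$. We may assume $r\geq6$. Fix $0<\sigma\leq1/8$, with $4\sigma\leq1-2\alpha$ in case (i). Put
\[
L=2r+5,\qquad\eta=\frac{\sigma}{6L},\qquad\beta=c_*\delta,\qquad A=\frac{5L}{c_*},\qquad T_\eps=A\frac{\eps|\log\eps|}{\delta}.
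\]
The small constant $c_*$ is independent of $\eps$ and $K$, and is chosen after the function $b$ below. In both cases $T_\eps\to0$. Implicit constants may depend on all these fixed parameters and on $K$.

\subsection{Hill's equation}
Choose a smooth, even, $2$-periodic function $b(\tau)$ of mean zero that is monotone on $[0,1]$, with $b(0)=1$ and $b(1)=-1$. We take it so close to a square wave that
\[
b_1:=\int_0^2b(\tau)\cos\pi\tau\,d\tau\geq\frac4\pi\Big(1-\frac\eta2\Big).
\]
Let $\omega=\pi/2$ and $\mu_+=(1+\eta)\beta/4$, and consider
\begin{equation}\label{hill}
z''+\omega^2\big(1+\tfrac12\beta b(\tau)\big)z=0.
\end{equation}

\begin{lem}\label{floq}
Let $c_*$ be small. The solution operator of \eqref{hill} from time $\tau'$ to time $\tau\geq\tau'$ has norm $\lesssim e^{\mu_+(\tau-\tau')}$. There is $\mu\geq(1-\eta)\beta/4$, $\mu=O(\beta)$, such that the solution with $z(0)=0$, $z'(0)=1$ satisfies $|z(2j)|\gtrsim\sinh(2j\mu)$ for all integers $j\geq0$.
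\end{lem}
\begin{proof}
The logarithmic derivative of $z'^2+\omega^2(1+\beta b/2)z^2$ is at most $\beta(b')_+/(2-\beta)$. Since $(b')_+$ has mean $1$, we have for $\beta\leq\eta$
\begin{equation}\label{mean}
\int_{\tau'}^\tau\frac{\beta(b')_+}{2-\beta}\leq2\mu_+(\tau-\tau')+C.
\end{equation}
This gives the first claim.

Let $(m_{ik})$ be the matrix that sends $(z,z')(0)$ to $(z,z')(2)$. Its determinant is $1$. Since $b$ is even, $m_{11}=m_{22}$, and this number is $-1+O(\beta)$. One iteration of Duhamel's formula gives
\begin{align*}
m_{12}&=-\frac\beta2\int_0^2b\sin^2\omega\tau\,d\tau+O(\beta^2)=\frac{\beta b_1}4+O(\beta^2),\\
m_{21}&=\frac{\beta\omega^2}2\int_0^2b\cos^2\omega\tau\,d\tau+O(\beta^2)=\frac{\beta\omega^2b_1}4+O(\beta^2).
\end{align*}
So the eigenvalues are $-e^{\pm2\mu}$, where $\sinh^22\mu=m_{12}m_{21}$. Thus $\mu=\pi b_1\beta/16+O(\beta^2)$, and $|z(2j)|=m_{12}\sinh(2j\mu)/\sinh2\mu$.
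\end{proof}

\subsection{The background solution}
Let $F$ be the odd $2$-periodic function with $F'(1+\tau)=-b(\tau)$, and put
\[
\psi(\tau,y)=\frac{F(|y|+\tau)+F(|y|-\tau)}{2|y|}.
\]
This is a smooth solution of $\psi_{\tau\tau}=\lap_y\psi$, even in $\tau$. On the unit sphere $\psi=0$ and $-\p_{|y|}\psi=b(\tau)$. We take the data of Lemma \ref{data} with $\psi_0=\psi(0,\cdot)$. For small $c_*$ and $\eps$ they satisfy \eqref{close} with $\delta/2$, as well as $h_0>0$ and $a\geq1$.

In case (i), Theorem \ref{T2} gives a smooth solution with these data on $[0,T_\eps]$. In case (ii) we may assume that there is one, since otherwise these data already have the property stated in Theorem \ref{T3}. We call it the background. We denote its velocity, enthalpy, flow and domain by $w$, $k$, $X$ and $G_t$. From now on $a$ and $q_j$ also refer to the background. Its data are bounded in every Sobolev space, so Theorem \ref{T2} gives, for every $s$,
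\begin{equation}\label{bg}
\NN_s\lesssim1,\qquad\|q_1\|_3\lesssim\delta,\qquad\|X-Y\|_s+\|w-u\|_s\lesssim\eps^{1-\sigma}\delta.
\end{equation}
Let $\nu=1$ in case (i) and $\nu=\eps^{1-\sigma}\delta$ in case (ii). Then
\begin{equation}\label{nu}
\|w\|_s\lesssim\nu,\qquad\|X-y\|_s\lesssim\nu T_\eps,\qquad\nu T_\eps|\log\eps|+\eps^{2-\lambda}\lesssim\delta\eps^{2\sigma}.
\end{equation}
The last inequality is where $\alpha<1/2$ is needed.

\begin{lem}\label{signal}
In Lagrangian coordinates, $g=k-p_0(y)-\beta\psi(t/\eps,y)$ satisfies $\|g\|_{C^1}+\|\hD g\|_{C^1}\lesssim\delta\eps^\sigma$. In particular $a=2+\beta b(t/\eps)+O(\delta\eps^\sigma)$.
\end{lem}
\begin{proof}
Here $c=1$ and $\lap\Phi$ is constant, so $|R_1|\lesssim\eps\|w\|_{C^2}\lesssim\eps\nu$. Therefore
\[
(\hD^2-\lap_y)\hD g=(\lap-\lap_y)q_1+R_1=O(\delta\nu T_\eps+\eps\nu)=O(\eps\nu|\log\eps|)\quad\text{in }L^2.
\]
The function $\hD g$ vanishes on $\p\Omega$. By Lemma \ref{data}, $\hD g$ and $\hD^2g$ are $O(\eps^{2-\lambda})$ in every norm at $t=0$. The energy estimate for the flat wave equation gives
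\[
\|\hD g\|_1+\|\hD^2g\|_0\lesssim\eps^{2-\lambda}+\nu T_\eps|\log\eps|\lesssim\delta\eps^{2\sigma}.
\]
Next, \eqref{wave} gives
\[
\lap_yg=\hD^2g+(\lap_y-\lap)k-\big(\nab_iw^j\nab_jw^i-\p_iu_0^j\p_ju_0^i\big).
\]
Since $\|w-u_0\|_{C^1}\lesssim T_\eps$, the last two terms are $O(\nu T_\eps)$. So $\|g\|_2\lesssim\delta\eps^{2\sigma}$. Finally, $g$ and $\hD g$ are bounded in every $H^s$, and $\delta\geq\eps$. Interpolation with $s$ large gives the $C^1$ bounds.
\end{proof}

We now extend the background to $\RR^3$. The functions $Y$ and $p$ are polynomials in $y$. Extend $X-Y$ and $k-p$ to functions of $y$ supported in $|y|<2$, using Seeley's linear extension operator in the radial variable. Then $X$ is a diffeomorphism of $\RR^3$, and we define $w$ by $w\circ X=\p_tX$. For small $c_*$, $k-p$ is small in $C^1$. So $k$ is positive in $G_t$ and negative outside, and \eqref{sign} holds for any $\DD_t$.

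\subsection{Upper bound for the relative energy}
Let $(\rho,v)$ be another smooth solution, with domain $\DD_t$. Let $\EE$ be its energy relative to $(w,k)$, and put $E=\EE^{1/2}$. In the next two lemmas we assume that
\begin{equation}\label{hyp}
\text{\eqref{geom} holds and }E\leq\eps^4\quad\text{on }[0,t_1]\subset[0,T_\eps].
\end{equation}

\begin{lem}\label{upper}
The set $\DD_t\triangle G_t$ lies within distance $O(\eps^2)$ of $\p G_t$, and $E(t)\lesssim E(0)e^{\mu_+t/\eps}$.
\end{lem}
\begin{proof}
By \eqref{geom}, the closures of $\DD_t$ and of its complement are unions of closed balls of radius $1/K$. Let $x\in\DD_t\triangle G_t$ have distance $d_0$ from $\p G_t$. Then the ball $B(x,d_0/2)$ meets $\DD_t\triangle G_t$ in a set of volume $\gtrsim\min(d_0,1/K)^3$. By \eqref{sign}, $\min(d_0,1/K)^4\lesssim\EE\leq\eps^8$. This proves the first claim.

We apply Lemma \ref{rel}. Near $G_t$, the functions $F_1$ and $\eps^2F_2$ are bounded in $C^2$ by \eqref{bg}, and they vanish on $G_t$. On $\DD_t\setminus G_t$ we thus have $|F_1|\lesssim d$ and $|F_2|\lesssim\eps^{-2}d^2\lesssim d$. By \eqref{use}, $J_1\lesssim\EE$.

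In Lagrangian coordinates, $k$ and $\eps Dk$ are bounded in $C^2$ and vanish for $|y|=1$. Their radial derivatives there are given by Lemma \ref{signal}. So at distance $O(\eps^2)$ from $\p G_t$,
\[
\frac{\eps Dk}{k}=\frac{\beta b'(t/\eps)}{2+\beta b(t/\eps)}+O(\delta\eps^\sigma).
\]
Since $\rho_kk=(1+O(\eps^2))P(\rho_k)$, we obtain
\[
J_2\leq\Big(\frac{\beta\,(b')_+(t/\eps)}{\eps(2-\beta)}+C\delta\eps^{\sigma-1}+C\Big)\EE.
\]
As $\delta\eps^{\sigma-1}T_\eps\to0$, the second claim follows from \eqref{mean} and Gronwall's lemma.
\end{proof}

By continuity, a solution with \eqref{geom} and $E(0)=0$ coincides with the background. We apply this to rotated and reflected copies of the background. It follows that the background is invariant under all orthogonal maps that preserve the $x_3$-axis, and so is its extension.

\subsection{An equation for a harmonic moment}
By symmetry, $X(t,e_1)=R(t)e_1$, where $R$ is the radius of the equator of $G_t$. If $a_e$ is the value of $a$ on the equator, then
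\begin{equation}\label{R}
R''=a_e-2(1-\lambda)R.
\end{equation}
Let $\ell$ be the integer nearest to $\omega^2/(2\eps^2)$, and put
\[
\phi=R^{-\ell}\operatorname{Re}(x_1+ix_2)^\ell,\qquad\mathcal M(t)=\int_{\DD_t}\rho\phi\,dx,\qquad z(\tau)=\ell^{1/4}\mathcal M(\eps\tau).
\]
Write $x'=(x_1,x_2,0)$. The domain $G_t$ is symmetric and $C^2$ close to the unit ball. So $R-|x'|\geq C^{-1}x_3^2-C\eps^2$ within distance $O(\eps^2)$ of $G_t$. In that region, which contains $\DD_t$,
\begin{equation}\label{decay}
|\phi|+\ell^{-1}|\nab\phi|+\ell^{-2}|\nab^2\phi|\lesssim\big(|x'|/R\big)^{\ell-2}\lesssim e^{-\ell\,|R-|x'||/C}\lesssim e^{-\ell x_3^2/C'}.
\end{equation}

\begin{lem}\label{moment}
Under \eqref{hyp},
\begin{gather}
\big|z''+\omega^2(1+\tfrac12\beta b)z\big|\lesssim\delta\eps^\sigma\big(|z|+|z'|+E\big),\label{ode}\\
|z|\lesssim\eps^{9/2}.\label{small}
\end{gather}
\end{lem}
\begin{proof}
Let $\bar w=(R'/R)x'$. By homogeneity, $(\p_t+\bar w\cdot\nab)\phi=0$ and $(\p_t+\bar w\cdot\nab)\nab\phi=-(R'/R)\nab\phi$. Hence $\mathcal M'=\int\rho(v-\bar w)\cdot\nab\phi$. We differentiate once more. The pressure does not contribute, because $\phi$ is harmonic and $P=0$ on $\p\DD_t$. We have $\nab\Phi\cdot\nab\phi=2(1-\lambda)\ell\phi$ and
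\[
D_t\bar w\cdot\nab\phi=\frac{R''}R\ell\phi+\frac{R'}R(v-\bar w)\cdot\nab\phi.
\]
With \eqref{R}, this gives the exact identity
\begin{equation}\label{exact}
\mathcal M''+2\frac{R'}R\mathcal M'+\frac{\ell a_e}R\mathcal M=Q:=\int_{\DD_t}\rho\,(v-\bar w)^i(v-\bar w)^j\nab_i\nab_j\phi\,dx.
\end{equation}

By symmetry, the horizontal part of $w-\bar w$ is $mx'$, where the function $m$ is axisymmetric, even in $x_3$, and zero on the equator. The horizontal part of $u$ is a multiple of $x'$ by a function of $t$ alone. So \eqref{bg} gives $\|m\|_{C^2}\lesssim\eps^{1-\sigma}\delta$. On $\DD_t\cup G_t$ it follows that
\[
|m|\lesssim\eps^{1-\sigma}\delta\big(|R-|x'||+x_3^2\big)\lesssim\eps^{1-\sigma}\delta\big(|R-|x'||+\ell^{-1}\big).
\]
By \eqref{decay}, $|m\nab\phi|+\ell^2m^2|\phi|\lesssim\eps^{1-\sigma}\delta$. Only horizontal components enter $Q$, so
\[
Q=\int_{\DD_t}\rho\Big((v-w)^i(v-w)^j\nab_i\nab_j\phi+2(\ell-1)m\,(v-w)\cdot\nab\phi+\ell(\ell-1)m^2\phi\Big)dx.
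\]
For the last term we use that $\int_{G_t}\rho_km^2\phi=0$ by symmetry, and that $\|\rho\one_{\DD_t}-\rho_k\one_{G_t}\|_{L^1}\lesssim E$ by \eqref{use}. We obtain $|Q|\lesssim\ell^2E^2+\ell\eps^{1-\sigma}\delta E$. Since $E\leq\eps^4$ and $\delta\geq\eps$,
\[
\eps^2\ell^{1/4}|Q|\lesssim\big(\eps^{3/2}+\eps^{1/2-\sigma}\delta\big)E\lesssim\delta\eps^\sigma E.
\]
By \eqref{nu} and Lemma \ref{signal}, $\eps R'/R=O(\delta\eps^\sigma)$ and $\eps^2\ell a_e/R=\omega^2(1+\beta b/2)+O(\delta\eps^\sigma)$. Thus \eqref{exact} implies \eqref{ode}.

For \eqref{small} we use the bound for the curvature. Consider the two balls of radius $1/K$ tangent to $\p\DD_t$ at a point $x$. By Lemma \ref{upper}, one lies inside and the other outside the unit ball, up to an error $o(1)$. This forces $N(x)=x/|x|+o(1)$. So each ray from the origin crosses $\p\DD_t$ exactly once. In spherical coordinates $(\varrho,\vartheta,\varphi)$, with azimuth $\varphi$, we therefore have $\DD_t=\{\varrho<S(\vartheta,\varphi)\}$, and $|S_{\varphi\varphi}|\lesssim1$ by \eqref{geom}. The function $S$ is within $O(\eps^2)$ of a function of $\vartheta$ alone. By interpolation, $S_\varphi^2\lesssim\eps^2\lesssim\ell^{-1}$. Now
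\[
\int_{\DD_t}\rho_k\phi\,dx=\iint\Gamma(\vartheta,\varphi)\cos\ell\varphi\,\sin\vartheta\,d\varphi\,d\vartheta,\qquad\Gamma=\int_0^S\rho_k\Big(\frac{\varrho\sin\vartheta}R\Big)^\ell\varrho^2d\varrho.
\]
Since $\rho_k$ does not depend on $\varphi$, \eqref{decay} gives
\[
|\Gamma_{\varphi\varphi}|\lesssim\big(|S_{\varphi\varphi}|+\ell S_\varphi^2\big)\Big(\frac{S\sin\vartheta}R\Big)^\ell\lesssim e^{-\ell\cos^2\vartheta/C}.
\]
Two integrations by parts in $\varphi$ show that $\int_{\DD_t}\rho_k\phi=O(\ell^{-5/2})$. By \eqref{use}, $\int_{\DD_t}(\rho-\rho_k)\phi=O(\eps E)$. Both are $O(\eps^5)$, which proves \eqref{small}.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Let $0\leq\chi\leq1$ be a smooth function of $\ell(1-|x|)$ that equals $1$ for $|x|\leq1-2/\ell$ and $0$ for $|x|\geq1-1/\ell$. We take the data
\[
h_0=k|_{t=0},\qquad v_0=\big(w+\gamma\chi\nab\phi\big)\big|_{t=0},
\]
where the number $\gamma>0$ is chosen so that $E(0)=\eps^L$. They agree with the data of the background near $\p\Omega$, so they are compatible. Both $\int\chi|\nab\phi|^2$ and $\int\chi^2|\nab\phi|^2$ are comparable to $\ell^2\int_\Omega|x'|^{2\ell-2}$, and hence to $\ell^{1/2}$. So $\gamma$ is comparable to $\eps^L\ell^{-1/4}$, and $\|\gamma\chi\nab\phi\|_r\lesssim\eps^L\ell^{r+1}\lesssim\eps^3$. Thus \eqref{close} holds. By symmetry,
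\[
z(0)=0,\qquad z'(0)=\eps\ell^{1/4}\gamma\int_\Omega\rho\chi|\nab\phi|^2dx,
\]
and the last number is comparable to $\eps^L$.

Suppose that a smooth solution with these data satisfies \eqref{geom} on $[0,T_\eps]$. Let $\tau_*$ be the first even integer with $\eps^Le^{\mu\tau_*}\geq\eps^{17/4}$. For small $\eps$ we have $\mu\tau_*\leq L|\log\eps|$. Since $\mu\geq\beta/5$, this gives $\eps\tau_*\leq T_\eps$. Since $\mu_+-\mu\leq3\eta\mu$ and $3\eta L=\sigma/2$, it also gives
\begin{equation}\label{gap}
\eps^Le^{\mu_+\tau_*}\lesssim\eps^{17/4-\sigma/2}=o(\eps^4).
\end{equation}
By Lemma \ref{upper} and continuity, \eqref{hyp} holds with $t_1=\eps\tau_*$, and $E(\eps\tau)\lesssim\eps^Le^{\mu_+\tau}$ for $\tau\leq\tau_*$.

Let $z_0$ be the solution of \eqref{hill} with the same initial values as $z$. We apply Duhamel's formula to \eqref{ode}, using Lemma \ref{floq} and $\delta\eps^\sigma\tau_*\lesssim\eps^\sigma|\log\eps|$. Gronwall's lemma first gives $|z|+|z'|\lesssim\eps^Le^{\mu_+\tau}$. Then, by \eqref{gap},
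\[
|z(\tau_*)-z_0(\tau_*)|\lesssim\eps^\sigma|\log\eps|\,\eps^Le^{\mu_+\tau_*}=o(\eps^{17/4}).
\]
On the other hand, Lemma \ref{floq} gives $|z_0(\tau_*)|\gtrsim\eps^L\sinh(\mu\tau_*)\gtrsim\eps^{17/4}$. Hence $|z(\tau_*)|\gtrsim\eps^{17/4}$. For small $\eps$ this contradicts \eqref{small}.\qed

\end{document}
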